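\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{MainTheorem}{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[equation]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\ag}{\widehat{\g}}
\newcommand{\aI}{\widehat I}
\newcommand{\aW}{\widehat W}
\newcommand{\eW}{\widetilde W}
\newcommand{\Uq}{\mathbf U_q}
\newcommand{\M}{\mathfrak M}
\newcommand{\La}{\mathfrak L}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\bE}{\mathbf E}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\sh}[1]{\langle #1\rangle}

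\title[Koszul tilting bundles on quiver varieties]{Koszul tilting bundles on quiver varieties and global crystal bases of level zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\g$ be a simple Lie algebra of type $D$ or $E$. We prove that every quiver variety attached to $\g$ carries a tilting bundle whose endomorphism algebra is Koszul. The classes of its simple modules form the global crystal base of a level $0$ extremal weight module of the quantum affine algebra, with all spectral parameters set equal to $1$. This is the analogue for quiver varieties of the theorem of Bezrukavnikov-Mirkovi\'c on canonical bases and the noncommutative Springer resolution. On the way we construct a categorical action of the affine Lie algebra $\ag$ on coherent sheaves on these varieties. The almost orthonormality of the global base then becomes a vanishing theorem for extension groups.
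\end{abstract}
\maketitle

\section{Introduction}

Nakajima \cite{Na02} identified extremal weight modules of quantum affine algebras of type $ADE$ with equivariant $K$-groups of quiver varieties, and proved that their global crystal bases are almost orthonormal. Varagnolo-Vasserot \cite{VV03} showed that global bases give the bases of these $K$-groups conjectured by Lusztig \cite{Lu00}. These results concern classes in $K$-theory. For Springer resolutions much more is known: Lusztig's basis consists of the classes of simple modules over a Koszul algebra which is derived equivalent to the variety \cite{BM}. We prove such a theorem for quiver varieties.

Let $\g$ be of type $D$ or $E$, and let $\lambda=\sum_{i\in I}m_i\varpi_i$ be a dominant weight. Details on the notation are given in \S2. The representation ring of $G_\lambda=\prod_i\mathrm{GL}_{m_i}$ acts on the extremal weight module $V(\lambda)$. Specializing it by the dimension homomorphism, we get a finite dimensional $\Uq'(\ag)$-module $W(\lambda)$. It has a global base $\{G(b)\mid b\in\B_W(\lambda)\}$, an integral form $W^\Z(\lambda)$ and a bilinear form $(\ ,\ )_W$. For a weight $\mu$ of $W(\lambda)$, let $\M(\mu)$ be the corresponding quiver variety with its conical $\C^*$-action, and let $\La(\mu)\subset\M(\mu)$ be the central fiber.

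\begin{MainTheorem}\label{thm:1}
There are $\C^*$-equivariant objects $\cE_b$, $S_b$ of $D^b(\operatorname{Coh}\M(\mu))$, indexed by the elements $b\in\B_W(\lambda)$ of weight $\mu$, with the following properties.

\textup{(1)} Up to a cohomological shift, $\cE=\bigoplus_b\cE_b$ is a tilting vector bundle. Thus $R\Hom(\cE,-)$ identifies $D^b(\operatorname{Coh}\M(\mu))$ with the derived category of finitely generated modules over $A=\End(\cE)$.

\textup{(2)} The grading of $A$ given by $\C^*$ is Koszul. The objects $S_b$ are supported on $\La(\mu)$, and correspond to the simple $A_0$-modules.

\textup{(3)} The map $G(b)\mapsto[S_b]$ gives an isomorphism
\[
 W^\Z(\lambda)\xrightarrow{\ \sim\ }\bigoplus_\mu K^{\C^*}(\La(\mu))
\]
which is compatible with the actions of the quantum affine algebra.

\textup{(4)} We have $\sum_k q^k\dim\Ext^k(S_b,S_{b'})=(G(b),G(b'))_W$. The inverse of this matrix at $q=-t$ is the matrix of Hilbert series of the spaces $\Hom(\cE_{b'},\cE_b)$. In particular its entries lie in $\Z_{\ge0}[[t]]$.
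\end{MainTheorem}

The action in (3) is given by Hecke correspondences and tautological line bundles. The main step is to lift it to a categorical action of $\ag$ (Theorem~\ref{thm:2}). This provides idempotents which cut out objects $S_b$ with classes $G(b)$. We show that there is no cancellation in their Euler pairings, so that Nakajima's almost orthonormality says that the $S_b$ are the simple objects of a $t$-structure. The $\cE_b$ are their projective covers.

The existence of some tilting bundle is due to Kaledin \cite{Kal}. The Koszul property and the relation with canonical bases were conjectured for conical symplectic resolutions by Hikita \cite{Hi}, who treated toric hyper-K\"ahler manifolds. Quiver varieties of type $A$ are parabolic Slodowy varieties, and for these see \cite{BM} and the recent work of Dumanski-Krylov \cite{DK}. For minimal resolutions of Kleinian singularities, Theorem~\ref{thm:1} is a form of the McKay correspondence \cite{KV}. To our knowledge the general case of types $D$ and $E$ was open. Since quiver varieties of type $A$ occur among those of type $D$, Koszul tilting bundles exist on all quiver varieties of Dynkin type.

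The categorical action of $\g$ is due to Cautis-Kamnitzer-Licata \cite{CKL3}, and affine actions in type $A$ appear in \cite{CK18}. The idea of deriving quiver Hecke relations from deformation classes is taken from \cite{CKL1} and from Cautis \cite{Ca}, who obtains them modulo certain `transient' morphisms. We need the exact relations, and prove them here. An algebraic categorification of extremal weight modules was given by Lee \cite{Lee}. Fang-He \cite{FH1,FH2} have proved Lusztig's positivity conjecture for modified quantum groups, which also implies that $(G(b),G(b'))_W$ has nonnegative coefficients. We do not use their results, but Lemma~\ref{lem:Dem} is the reduction to Demazure modules that they employ.

\section{Preliminaries}

\subsection{Affine Lie algebra}
Let $\aI=I\sqcup\{0\}$ be the Dynkin diagram of $\ag$. It is a tree. We write $i\sim j$ for adjacent vertices, and $i\perp j$ for distinct nonadjacent vertices. The unique neighbour of $0$ is denoted by $1$, so the highest root of $\g$ is $\theta=\varpi_1$. Let $\delta=\sum a_i\alpha_i$. We identify roots with coroots, and regard weights of $\g$ as level $0$ weights.

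Let $W\subset\aW\subset\eW$ be the finite, affine and extended affine Weyl groups. Translations act by $t_\xi(\alpha)=\alpha-(\xi,\alpha)\delta$. The extended affine braid group has generators $T_w$ $(w\in\eW)$. Put $Y_i=T_{t_{\varpi_i}}$. In the Bernstein presentation \cite[Ch.~3]{Mac}, the group is generated by $T_i$ $(i\in I)$ and the commuting elements $Y_i$, subject to the braid relations and
\begin{equation}\label{eq:Bern}
 T_iY_j=Y_jT_i\quad(j\ne i),\qquad
 T_iY_i^{-1}T_iY_i^{-1}=\prod_{j\in I,\ j\sim i}Y_j^{-1}.
\end{equation}
We have $T_0=Y_1T_{s_\theta}^{-1}$.

\begin{Lemma}\label{lem:triple}
If $J\subset\aI$ has at most three elements, some $w\in\eW$ maps $\{\alpha_j\}_{j\in J}$ into $\{\alpha_i\}_{i\in I}$.
\end{Lemma}

\begin{proof}
We may assume $0\in J$. By inspection, for every prime at least four of the $a_i$ are not divisible by it. So the $a_i$ with $i\notin J$ are coprime. Hence there is a weight $\xi$ with $(\xi,\alpha_0)=1$ and $(\xi,\alpha_j)=0$ for $j\in J\setminus\{0\}$. The roots $t_\xi\alpha_j$ are roots of $\g$, and they form a base of the system of all roots in their span. Such a set is $W$-conjugate to a set of simple roots.
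\end{proof}

\subsection{Extremal weight modules}\label{ss:ext}
We follow the conventions of \cite{Na02}. In particular $\psi$ is the anti-automorphism with $\psi(e_i)=q^{-1}t_i^{-1}f_i$ and $\psi(f_i)=q^{-1}t_ie_i$, and $S_w$ denotes the Weyl group action on extremal vectors. Let $\operatorname{Irr}G_\lambda$ be the set of irreducible characters of $G_\lambda$. We use the following results of \cite[Theorems 1 and 3]{Na02}; see also \cite{BN}.

\begin{itemize}
\item[(V1)] $V(\lambda)$ embeds in $\bigotimes_iV(\varpi_i)^{\otimes m_i}$, with $u_\lambda$ going to the tensor product of the generators. The ring $R(G_\lambda)$ acts on $V(\lambda)$ by $\Uq'(\ag)$-endomorphisms, as symmetric Laurent polynomials in the automorphisms $z_{i,\nu}$ of weight $\delta$ of the factors.
\item[(V2)] There is a finite set $\B_W(\lambda)$ such that the elements $sG(b)$, with $s\in\operatorname{Irr}G_\lambda$ and $b\in\B_W(\lambda)$, are distinct and form the global base. Those of weight in $\lambda+\Z\delta$ are the $su_\lambda$.
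\item[(V3)] There is a symmetric bilinear form with $(xu,u')=(u,\psi(x)u')$, for which the $su_\lambda$ are orthonormal and the global base is orthonormal modulo $q\Z[q]$.
\end{itemize}

Let $W(\lambda)$ be the quotient of $V(\lambda)$ in which each $s$ acts by $\dim s$, and let $W^\Z(\lambda)$ be the $\Z[q^{\pm1}]$-span of the images of the $G(b)$. We set
\begin{equation}\label{eq:form}
 (G(b),G(b'))_W=\sum_{s\in\operatorname{Irr}G_\lambda}\dim s\cdot(sG(b),G(b'))\in\delta_{bb'}+q\Z[q].
\end{equation}

\begin{Lemma}\label{lem:Dem}
Every element of the global base of $V(\lambda)$ has the form $g\,S_wu_\lambda$, with $w\in\aW$ and $g$ in the global base of $\Uq^+(\ag)$.
\end{Lemma}

\begin{proof}
By \cite[8.2.2]{Kas} there is an isomorphism $V(w\lambda)\cong V(\lambda)$ which preserves global bases and sends $u_{w\lambda}$ to $S_wu_\lambda$. So each $gS_wu_\lambda$ is zero or lies in the global base. It remains to see that the spaces $V_w=\Uq^+(\ag)S_wu_\lambda$ span $V(\lambda)$. If $(w\lambda,\alpha_i)\le0$, then $V_w$ is stable under $f_i$. Otherwise $V_w\subset V_{s_iw}$, and the latter is stable under $f_i$. Hence $\sum_wV_w$ is a submodule.
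\end{proof}

\subsection{Quiver varieties}
We refer to \cite{Na98,Na01}. Let $W_i=\C^{m_i}$ and $\mu=\lambda-\sum v_i\alpha_i$. The variety $\M(\mu)$ parametrizes framed representations $(V_i)_{i\in I}$ of dimension $(v_i)$ which satisfy the moment map equation and have no nonzero subrepresentation killed by the maps $V_i\to W_i$. It is nonempty exactly when $\mu$ is a weight of the simple $\g$-module with highest weight $\lambda$. In that case it is smooth, symplectic and connected \cite{CB}, and it is a point if $\mu\in W\lambda$. We have $H^{>0}(\M(\mu),\cO)=0$.

All $\M(\mu)$ are projective over one affine cone $\M_0$, and $\La(\mu)$ is the fiber over the vertex. The fiber product $\M(\mu)\times_{\M_0}\M(\mu')$ has at most half the dimension of the product.

The group $\C^*$ scales all arrows with weight $1$. We write $\{1\}$ for the shift of the equivariant structure, so that a function of degree $k$ is a morphism $\cO\to\cO\{k\}$. For $i\in I$ there is a tautological complex
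\[
 V_i\{-1\}\to\widetilde V_i\to V_i\{1\},\qquad \widetilde V_i=W_i\oplus\bigoplus_{j\in I,\ j\sim i}V_j ,
\]
whose first map is injective. Let $\varepsilon_i$ be the corank of the second map, and let $n=(\mu,\alpha_i)$. For $s\ge\max(0,-n)$, the locus $\{\varepsilon_i\ge s\}$ is empty or has codimension $s(s+n)$. The line bundle $\cL=\bigotimes_i(\det V_i)^{-2}$ is ample.

\subsection{Hecke kernels}\label{ss:K}
A \emph{kernel} is an object of the equivariant bounded derived category of $\M(\mu)\times\M(\mu')$ supported on the fiber product over $\M_0$. Convolution is written as a product, and $1_\mu$ is the diagonal. Put $\sh1=[1]\{-1\}$ and $\Hom^d(X,Y)=\Hom(X,Y\sh d)$. These spaces are finite dimensional, so the Krull-Schmidt theorem holds. We have $\End^0(1_\mu)=\C$.

For $\zeta\in\C^I$, moving the value of the moment map along $\C\zeta$ deforms all $\M(\mu)$. Let $\vartheta_\zeta\in\End^2(1_\mu)$ be the Kodaira-Spencer class. For a kernel $K$, the element
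\[
 d_\zeta(K)=\vartheta_\zeta K-K\vartheta_\zeta\in\End^2(K)
\]
is the obstruction to deforming $K$. It is linear in $\zeta$, is natural in $K$, and satisfies the Leibniz rule for convolution.

For $i\in I$, let $E_i^{(r)}1_\mu$ and $F_i^{(r)}1_\mu$ be the kernels of \cite{CKL3}. They are line bundles on the smooth Lagrangian Hecke correspondences, and change the weight by $r\alpha_i$ and $-r\alpha_i$. Let $Y_i$ be the kernel of tensoring with $\det V_i$. We use the following results, where $i,j\in I$, $n=(\mu,\alpha_i)$, and a polynomial in $q$ as a coefficient means a direct sum of shifts $\sh d$. The first three are from \cite[Theorem 3.2]{CKL3} and \cite{CKL1}.

\begin{itemize}
\item[(K1)] The right and left adjoints of $E_i1_\mu$ are $F_i\sh{n+1}$ and $F_i\sh{-n-1}$.
\item[(K2)] We have $E_i^r\cong[r]!\,E_i^{(r)}$ and $F_i^r\cong[r]!\,F_i^{(r)}$. If $n\ge0$, then $E_iF_i1_\mu\cong F_iE_i1_\mu\oplus[n]1_\mu$, and symmetrically if $n\le0$. Further, $E_iF_j\cong F_jE_i$ for $i\ne j$, $E_iE_j\cong E_jE_i$ for $i\perp j$, and $E_iE_jE_i\cong E_i^{(2)}E_j\oplus E_jE_i^{(2)}$ for $i\sim j$.
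\item[(K3)] If $\zeta_i=0$, then $E_i$ deforms along $\zeta$. If $\zeta$ is the $i$th coordinate vector, then $E_i\vartheta_\zeta E_i\colon E_i^2\to E_i^2\sh2$ induces an isomorphism between the summands $E_i^{(2)}\sh1$ of the two sides. For $i\sim j$ there is a morphism $E_iE_j\sh{-1}\to E_jE_i$ whose cone $E_{ij}$ deforms along $\zeta$ whenever $\zeta_i+\zeta_j=0$.
\end{itemize}

Let $T_i1_\mu$ be the convolution of the Rickard complex, which has the term $F_i^{(n+s)}E_i^{(s)}\sh{-s}$ in degree $-s$, for $s\ge\max(0,-n)$. It is an invertible kernel from $\mu$ to $s_i\mu$ \cite{CKL2}. For $n<0$ our normalization differs from that of \cite{CK12} by a shift $\{\cdot\}$. For an invertible kernel $g$, put $g(K)=gKg^{-1}$.

\begin{itemize}
\item[(K4)] Up to shifts $\{\cdot\}$, the $T_i$ satisfy the braid relations, $T_i(E_j)\cong E_j$ for $i\perp j$, and $T_i(E_j)\cong E_{ij}$, $T_j(E_{ij})\cong E_i$ for $i\sim j$ \cite{CK12}.
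\item[(K5)] Up to shifts, the $T_i$ and $Y_i$ satisfy \eqref{eq:Bern} \cite[\S7]{CKL3}.
\item[(K6)] If $X$ has weight $\mu$, $E_iX=0$ and $0\le k\le n$, then
\[
 T_iF_i^{(k)}X\cong F_i^{(n-k)}X\sh{-k(n-k)}\{k\}
\]
(\cite[Theorem 6.6]{CR}, \cite{CKL2}). This is proved by cancelling summands in the Rickard complex. So it also holds in the quotient by a thick subcategory stable under $E_i$ and $F_i$.
\end{itemize}

\begin{Lemma}\label{lem:shift}
The braid relations, the relations \eqref{eq:Bern}, and the isomorphisms $T_i(E_j)\cong E_j$ $(i\perp j)$ and $T_iT_j(E_i)\cong E_j$ $(i\sim j)$ hold without any shift.
\end{Lemma}

\begin{proof}
On the Grothendieck group of kernels, $T_i$ acts by one of Lusztig's symmetries \cite[Ch.~5, 37, 39]{LuB}. For these the braid relations and the last two identities hold exactly. A nonzero sheaf $K$ satisfies $[K]\ne[K\{m\}]$ for $m\ne0$, as one sees from the Hilbert series of an ample twist. So no shift occurs in these relations. For $j\ne i$ the kernel $Y_j$ commutes with $E_i^{(r)}$, $F_i^{(r)}$ and $T_i$, since they do not change $V_j$.

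For the last relation in \eqref{eq:Bern} we may assume $n\ge0$, the other case being conjugate to this one. Over $U=\{\varepsilon_i=0\}$, the kernel $T_i=F_i^{(n)}$ is a line bundle on a graph, which replaces $V_i$ by a bundle $V_i'$ of rank $v_i+n$ with
\[
 0\to V_i'\{-1\}\to\widetilde V_i\to V_i\{1\}\to0 .
\]
In the opposite direction, $T_i$ is $E_i^{(n)}\{n\}$, and $E_i^{(n)}F_i^{(n)}$ is the identity over $U$. So over $U$ the left hand side is $(\det V_i\otimes\det V_i')^{-1}\{n\}\cong(\det\widetilde V_i)^{-1}$, as required. This determines the shift, because invertible functions on $U$ are constant. Indeed, the complement of $U$ has codimension at least $2$ if $n>0$. If $n=0$ it is empty, or an irreducible divisor which has degree $-2$ on the lines of its ruling.
\end{proof}

We thus have an invertible kernel $T_w$ for every $w\in\eW$, well defined up to isomorphism.

\begin{Lemma}\label{lem:sheaf}
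A product of kernels $E_i^{(r)}$, $F_i^{(r)}$ with pairwise distinct $i\in I$ is a sheaf. In particular it has no endomorphisms of negative degree.
\end{Lemma}

\begin{proof}
Consider the iterated fiber product of the Hecke correspondences. By stability, each $V_j$ embeds canonically in a product of framing spaces indexed by paths starting at $j$. These subspaces and the point of $\M_0$ determine the representation. Each intermediate representation shares each $V_j$ with one of the two ends. So the projection to the two ends is injective, and its image lies in their fiber product over $\M_0$. Hence the iterated fiber product has the expected dimension, no higher Tor appears, and we are pushing a sheaf forward along a finite map.
\end{proof}

\subsection{Quiver Hecke algebras}\label{ss:KLR}
Choose signs $\epsilon_{ij}=-\epsilon_{ji}$ for $i\sim j$. An action of the quiver Hecke algebra consists of \emph{dots} $x\in\End^2(E_i)$ and \emph{crossings} $\tau\in\Hom^{-(\alpha_i,\alpha_j)}(E_iE_j,E_jE_i)$ at all weights, subject to the following relations. Subscripts indicate positions in a product.
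\begin{itemize}
\item[(R1)] On $E_iE_j$ we have $\tau x_1-x_2\tau=x_1\tau-\tau x_2=\delta_{ij}$.
\item[(R2)] On $E_iE_j$, $\tau^2$ is $0$, $1$ or $\epsilon_{ij}(x_1-x_2)$ according as $i=j$, $i\perp j$ or $i\sim j$.
\item[(R3)] On $E_iE_jE_k$, $\tau_1\tau_2\tau_1-\tau_2\tau_1\tau_2$ is $\epsilon_{ij}$ if $i=k\sim j$, and is $0$ otherwise.
\end{itemize}
We need two facts.

First, such an action together with (K1), (K2) and the finiteness properties in \S\ref{ss:K} extends to a $2$-representation of the Khovanov-Lauda-Rouquier $2$-category \cite[Theorem 1.1]{CL}. In particular, for $i\ne j$:
\begin{itemize}
\item[(M)] The right mate $E_jF_i\to F_iE_j$ of $\tau\colon E_iE_j\to E_jE_i$ is invertible. Its inverse is the left mate of $\tau\colon E_jE_i\to E_iE_j$, up to a constant depending only on $i$ and $j$.
\end{itemize}
The left adjunction used here is determined by the right adjunction and by $x$, $\tau$ for the single vertex $i$ \cite{Br}. So it does not depend on $j$.

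Second, in characteristic $0$ the classes of the self-dual indecomposable projective modules over the quiver Hecke algebra form the global base of $\Uq^+$ \cite{VV11}.

\section{A categorical action of the affine Lie algebra}

\subsection{Relations for two vertices}
Let $\zeta^i$ be the $i$th coordinate vector of $\C^I$. Define the dot on $E_i$ to be $d_{\zeta^i}(E_i)$. By (K3), $d_\zeta(E_i)=\zeta_ix$ for every $\zeta$.

\begin{Proposition}\label{prop:two}
There are crossings for the vertices in $I$ which satisfy all relations \textup{(R1)--(R3)} involving at most two distinct vertices. The crossing on $E_i^2$ is uniquely determined by \textup{(R1)}.
\end{Proposition}

\begin{proof}
For $i\ne j$, every morphism $E_iE_j\to E_jE_i\sh d$ commutes with all $d_\zeta$. So it satisfies (R1). If $i\perp j$, choose an isomorphism and its inverse as the crossings.

Let $i\sim j$, and take the morphism in (K3) as the crossing $E_iE_j\to E_jE_i\sh1$. For $\zeta=\zeta^i-\zeta^j$, the class $d_\zeta$ vanishes on its cone. Now $d_\zeta$ is the action of a Hochschild class. In a dg model it therefore acts on the cone by a triangular matrix, with the difference of the two dots on the diagonal. The component of a null-homotopy from $E_jE_i$ to $E_iE_j$ is a closed morphism of degree $1$. Its two composites with the first crossing are this difference. Multiplying it by a sign, we get the second crossing and (R2).

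Next consider $E_i^2$. Put $\sigma=x_1+x_2=d_{\zeta^i}(E_i^2)$ and $D=x_1-x_2$. Let $e$ be the inclusion of the summand $E_i^{(2)}\sh1$. By (K3),
\[
 (e,De)\colon E_i^{(2)}\sh1\oplus E_i^{(2)}\sh{-1}\to E_i^2
\]
is an isomorphism. We use it to write morphisms as $2\times2$ matrices, and call a matrix \emph{scalar} if it has the form $c\oplus c$. By naturality $\sigma$ is scalar. Write $D^2e=e\,c_0+De\,c_1$. We claim that $c_1=0$.

For $j\ne i$ let $M\colon E_i^2E_j\to E_jE_i^2$ be the composite of two crossings, and $M'$ the composite in the other direction. Adjunction gives
\[
 \Hom^d(E_i^{(2)}E_j,E_jE_i^{(2)})\cong\Hom^{d+2(\alpha_i,\alpha_j)}(F_jE_i^{(2)},E_i^{(2)}F_j).
\]
By Lemma~\ref{lem:sheaf} this vanishes when $d$ is less than the degree of $M$. So $Me$ has no component along $De$. As $M$ commutes with $D$, it is scalar. The same holds for $M'$.

Now choose $j\sim i$, and let $y$ be the dot on $E_j$. Then
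\[
 4M'M=4(x_1-y)(x_2-y)=(\sigma-2y)^2-D^2 .
\]
Hence $D^2$ is scalar on $E_i^2E_j$, that is, $c_1E_j=0$. Similarly $E_jc_1=0$. Let $\mu$ be the source weight of $c_1$. If $(\mu,\alpha_j)>0$, then $1_\mu$ is a summand of $E_jF_j1_\mu$ up to shift, and the first equation gives $c_1=0$. Otherwise $(\mu+2\alpha_i,\alpha_j)<0$, and the second equation gives $c_1=0$ in the same way.

Define $\tau$ on $E_i^2$ by $\tau e=0$, $\tau De=2e$. Then $\tau^2=0$, $\tau\sigma=\sigma\tau$ and $\tau D+D\tau=2$, which gives (R1). If $\tau'$ also satisfies (R1), then $\rho=\tau-\tau'$ has $\rho x_1=x_2\rho$, and $\rho\tau=0$ because $\End^{-4}(E_i^2)=0$. Thus $\rho=\rho(x_1\tau-\tau x_2)=0$. The same argument proves (R3) on $E_i^3$: the difference $\rho$ of the two triple products has $\rho x_1=x_3\rho$, and $\rho\tau_1\in\End^{-8}(E_i^3)=0$.

Since $M$ and $M'$ are scalar, (R3) holds on $E_i^2E_j$ and $E_jE_i^2$. For $i\perp j$ it follows on $E_iE_jE_i$ by inverting crossings. For $i\sim j$, the relations already proved show that $\epsilon_{ij}\tau_1\tau_2\tau_1$ and $-\epsilon_{ij}\tau_2\tau_1\tau_2$ are orthogonal idempotents on $E_iE_jE_i$, with images $E_jE_i^{(2)}$ and $E_i^{(2)}E_j$. By (K2) and the Krull-Schmidt theorem their sum is $1$.
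\end{proof}

\subsection{The affine vertex}
We write $\bE_i$ for $E_i$ together with its dot. An isomorphism $g(\bE_i)\cong\bE_j$ is required to respect the dots.

\begin{Lemma}\label{lem:dT}
If $\zeta_i=0$, then $d_\zeta(T_i)=0$.
\end{Lemma}

\begin{proof}
Write $d_\zeta(T_i1_\mu)=T_i\beta$, where
\[
 \beta\in HH^2(\M(\mu))=H^0(\textstyle\bigwedge^2\mathcal T)\oplus H^1(\mathcal T)
\]
and $\mathcal T$ is the tangent bundle. Let $n=(\mu,\alpha_i)$. The $s$th term of the Rickard complex is supported over $\{\varepsilon_i\ge s\}$ in the source.

If $n\ne0$, let $U$ be the open set where $\varepsilon_i=\max(0,-n)$. Over $U$, the kernel $T_i$ is a shifted divided power, so $d_\zeta$ vanishes on it. If $n=0$, let $U=\{\varepsilon_i\le1\}$. Over $U$, the kernel $T_i$ is the cone of the counit $F_iE_i\sh{-1}\to1_\mu$. This cone deforms, since $E_i$ deforms together with its adjoint and the counit. In both cases $\beta|_U=0$. The complement of $U$ has codimension at least $2$, so $\beta=0$.
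\end{proof}

\begin{Proposition}\label{prop:affine}
Put $\bE_0=T_1T_0(\bE_1)$. Then $T_w(\bE_i)\cong\bE_j$ whenever $i,j\in\aI$, $w\in\eW$ and $w\alpha_i=\alpha_j$.
\end{Proposition}

\begin{proof}
Consider the relations
\begin{equation}\label{eq:moves}
 T_i(\bE_j)\cong\bE_j\quad(i\perp j),\qquad T_iT_j(\bE_i)\cong\bE_j\quad(i\sim j).
\end{equation}
If they hold for all vertices of a subdiagram, the assertion holds for its Weyl group. This is the usual induction on the length, in which one splits off from $w$ a factor lying in a parabolic subgroup of rank two \cite[8.20]{Ja}.

If $d_\zeta(g)=0$, then conjugation by $g$ commutes with $d_\zeta$. So for $i,j\in I$ the first relation in \eqref{eq:moves} follows from Lemmas~\ref{lem:shift} and \ref{lem:dT}. For the second, $T_j$ carries the dot of $E_i$ to $d_{\zeta^i}(E_{ji})$, and $T_i$ carries $d_{\zeta^j}(E_{ji})$ to the dot of $E_j$. These two classes are equal by (K3). Also $Y_k(\bE_j)\cong\bE_j$ for $k\ne j$, since line bundles $\det V_k$ deform.

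We check \eqref{eq:moves} for pairs containing $0$. For $j\in I\setminus\{1\}$ we have $s_\theta\alpha_j=\alpha_j$. So $T_0=Y_1T_{s_\theta}^{-1}$ fixes $\bE_j$.

Choose $j\in I$ with $j\sim1$, and put $g=T_0T_1T_j$. Then $gT_0g^{-1}=T_1$, $gT_1g^{-1}=T_j$ and $g(\bE_1)\cong T_0(\bE_j)\cong\bE_j$. It follows that $g(\bE_0)\cong T_jT_1(\bE_j)\cong\bE_1$. Conjugation by $g$ therefore reduces $T_0T_1(\bE_0)\cong\bE_1$ to the known relation $T_1T_j(\bE_1)\cong\bE_j$.

It remains to see that $T_j$ fixes $\bE_0$ for $j\in I\setminus\{1\}$. This is clear if $j\perp1$. If $j\sim1$, then $\bE_0\cong T_1T_jT_0T_1(\bE_j)$, and
\[
 T_j\,T_1T_jT_0T_1=T_1T_jT_0T_1\,T_0,\qquad T_0(\bE_j)\cong\bE_j .
\]
This proves the assertion for $\aW$.

Finally, let $\pi\ne1$ have length $0$. Write $t_{\varpi_k}=\pi w$ with $k\in I$ and $w\in\aW$, and choose $j\in I\setminus\{k\}$. Then $w\alpha_j=\alpha_{\pi^{-1}j}$, so $\bE_j\cong Y_k(\bE_j)\cong T_\pi(\bE_{\pi^{-1}j})$. The relations \eqref{eq:moves} and $T_\pi T_iT_\pi^{-1}=T_{\pi i}$ extend this to all vertices.
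\end{proof}

Define $F_0$ and the divided powers by the same conjugation. The element $g$ in the proof shows that $T_0$ is the Rickard complex of $E_0$, $F_0$. By Lemma~\ref{lem:triple}, any three vertices can be conjugated into $I$ simultaneously. Consequently:
\begin{itemize}
\item (K1), (K2) and (K6) hold for $\aI$.
\item A product of at most three kernels $E_i$, $F_i$ with distinct $i\in\aI$ has no endomorphisms of negative degree.
\item Proposition~\ref{prop:two} holds for $\aI$. Indeed, we transport the crossings for each pair $\{0,j\}$. The dots agree with the given ones by Proposition~\ref{prop:affine}, and then so do the crossings on $E_0^2$ and $E_j^2$, by uniqueness.
\end{itemize}
Applying \S\ref{ss:KLR} to each pair of vertices, we also obtain (M).

\subsection{Relations for three vertices}
From now on we index the categories by the weights $\mu\in\lambda+\sum_{i\in\aI}\Z\alpha_i$, with $\M(\mu)$ depending only on $\mu$ modulo $\delta$. These weights are the vertices of a tiling of an affine space by unit cubes, with edges in the directions $\alpha_i$. Each crossing for $i\ne j$ belongs to a square, and each relation (R3) for distinct $i,j,k$ belongs to a $3$-cube.

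Divide the vertices of the tree $\aI$ into even and odd ones, so that neighbours have opposite parity. Put $G_i=E_i$ for $i$ even and $G_i=F_i$ for $i$ odd. These kernels commute with each other up to isomorphism. For a cube $\square$ with set of directions $J$, let $G_\square$ be the product of the $G_i$ $(i\in J)$ along its edges. The cubes with $G_\square\ne0$ form a cubical complex $C$.

\begin{Lemma}\label{lem:End}
If $\square\in C$ has dimension at most $3$, then $\End^0(G_\square)=\C$.
\end{Lemma}

\begin{proof}
We use induction on the dimension. Choose a direction $i$ having at most one neighbour among the other directions, and write $G_\square=G_iX$. We treat the case $G_i=E_i$; the other is symmetric. Let $n$ and $n'$ be the pairings of $\alpha_i$ with the source and the target of $X$. Then $n'\in\{n,n+1\}$.

If $n'<0$, then (K1) and (K2) give
\[
 \End^0(E_iX)\cong\End^{2n'}(F_iX)\oplus\bigoplus_{r=0}^{-n'-1}\End^{-2r}(X)=\End^0(X).
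\]
Otherwise $n+2>0$. We write $G_\square\cong XE_i$ and use adjunction on the right:
\[
 \End^0(XE_i)\cong\End^{-2n-4}(XF_i)\oplus\bigoplus_{r=0}^{n+1}\End^{-2r}(X)=\End^0(X).\qedhere
\]
\end{proof}

The next proof is modelled on the use of Laufer's sequences in lattice cohomology \cite{Ne}.

\begin{Lemma}\label{lem:C}
$H_k(C,\Z)=0$ for $k\ge2$.
\end{Lemma}

\begin{proof}
Let $\square\in C$, and let $i$ not be one of its directions. Suppose $(\nu,\alpha_i)<0$ for all vertices $\nu$ of $\square$. Then the prism $\square+[0,\alpha_i]$ lies in $C$. Indeed its kernel is $E_iG_\square$ or $G_\square F_i$, and $1_\nu$ is a summand of $F_iE_i1_\nu$ up to shift. Similarly, if $(\nu,\alpha_i)>0$ for all $\nu$, then $\square+[-\alpha_i,0]$ lies in $C$.

Let $C[x,y]$ be the part of $C$ in the box $x\le\nu\le y$, and write $y-x=\sum z_i\alpha_i$. Suppose $z_i>0$ and $(x,\alpha_i)<0$. Every vertex $\nu$ of the lower facet in the direction $i$ has $(\nu,\alpha_i)\le(x,\alpha_i)<0$. So $C[x,y]$ collapses onto $C[x+\alpha_i,y]$. In the same way it collapses onto $C[x,y-\alpha_i]$ if $z_i>0$ and $(y,\alpha_i)>0$.

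Fix $c\in\aI$ with $a_c$ maximal, and consider a box with $z_c\le1$. Perform these collapses in directions $i\ne c$ for as long as possible. For the final box, $z=y-x$ satisfies $(z,\alpha_i)\le0$ for all $i\ne c$. The vector $z-z_c\delta/a_c$ satisfies the same inequalities and is supported on $\aI\setminus\{c\}$. On each component of this diagram of finite type, it is therefore zero or has strictly negative coordinates. If $z_c=0$, this gives $z=0$. If $z_c=1$, it cannot be zero on a component, since the component contains a leaf $i$ of $\aI$, and $0<a_i/a_c<1$. Thus $z_i<a_i/a_c\le1$ for $i\ne c$.

So the final box is a point or an edge, and $C[x,y]$ has no homology in positive degrees when $z_c\le1$. Cutting an arbitrary box into such slabs, the Mayer-Vietoris sequence gives $H_k(C[x,y])=0$ for $k\ge2$. Every cycle lies in a box.
\end{proof}

\begin{MainTheorem}\label{thm:2}
The kernels $E_i$ $(i\in\aI)$ carry an action of the quiver Hecke algebra of $\ag$. Hence the equivariant derived categories of the varieties $\M(\mu)$ form a $2$-representation of the Khovanov-Lauda-Rouquier $2$-category of $\ag$.
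\end{MainTheorem}

\begin{proof}
Only (R3) for distinct $i,j,k$ remains. Fix a $3$-cube, and denote this relation on $E_iE_jE_k$ by $R(i,j,k)$.

Let $X$ stand for $E_jE_k$ or $E_kE_j$. Then $R(i,j,k)$ says that the double crossings $E_iX\to XE_i$ are natural with respect to $\tau\colon E_jE_k\to E_kE_j$. By taking right mates, it says the same of the isomorphisms $XF_i\to F_iX$. By (M), their inverses are the left mates of the double crossings $XE_i\to E_iX$, up to a constant which is the same for both $X$. Hence $R(i,j,k)$ is equivalent to $R(j,k,i)$. If $j\perp k$, inverting $\tau$ shows that it is equivalent to $R(i,k,j)$. A tree has no triangles, so the six relations on a cube are all equivalent.

Order $\aI$ so that the odd vertices come first. For $i<j$, take the crossing $E_iE_j\to E_jE_i$ and pass to right mates in those of $i,j$ which are odd. This gives an isomorphism between $G_iG_j$ and $G_jG_i$. For $i<j<k$, the mate of $R(i,j,k)$ is the commutativity of the hexagon formed by these isomorphisms.

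For a cube outside $C$ there is nothing to prove. For a cube $\square\in C$, the hexagon commutes up to a scalar $c(\square)\in\C^*$, by Lemma~\ref{lem:End}. The cochain $c$ is a cocycle. Indeed, the $24$ orderings of the product for a $4$-cube of $C$ are the vertices of a permutohedron, whose square faces commute and whose hexagonal faces come from the eight facets of the cube.

By Lemma~\ref{lem:C} we have $H^3(C,\C^*)=\Hom(H_3(C),\C^*)=0$. So we can make all hexagons commute by multiplying the crossing $E_iE_j\to E_jE_i$ $(i<j)$ on each square of $C$ by a scalar. We divide the opposite crossing on the same square by this scalar. This preserves (M) and all relations involving two vertices.
\end{proof}

\section{A study of the simple objects}

\subsection{The extremal weight space}
Let $\D$ be the direct sum, over the weights $\mu$ of $\g$, of the categories of equivariant bounded coherent complexes on $\M(\mu)$ supported on $\La(\mu)$. It is a Krull-Schmidt category. Its \emph{split} Grothendieck group $K^\oplus$ is a free $\Z[q^{\pm1},t^{\pm1}]$-module, where $q$ acts by $\sh{-1}$ and $t$ by $\{-1\}$. By (K2), $\Uq'(\ag)$ acts on $K^\oplus\otimes\Q(q)$.

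Let $P$ be the structure sheaf of the point $\M(\lambda)$. All weights lie in the convex hull of $W\lambda$, so $[P]$ is an extremal vector. We obtain a homomorphism
\[
 \Psi\colon V(\lambda)\to K^\oplus\otimes\Q(q),\qquad u_\lambda\mapsto[P].
\]
Define $\phi\colon R(G_\lambda)\to\Q(q)[t^{\pm1}]$ by $\Psi(su_\lambda)=\phi(s)[P]$. Since $R(G_\lambda)$ acts by module endomorphisms, $\Psi(su)=\phi(s)\Psi(u)$ for all $u$. In particular $\phi$ is a ring homomorphism. The following proposition is the absence of cancellation mentioned in the introduction.

\begin{Proposition}\label{prop:phi}
$\phi(s)=\dim s$ for all $s\in R(G_\lambda)$.
\end{Proposition}

\begin{proof}
Fix $i\in I$ and put $m=m_i$. It is enough to treat the elementary symmetric polynomials $\mathsf e_k$ in $z_{i,1},\dots,z_{i,m}$. Put $P_k=F_i^{(k)}P$ and $N=k(m-k)$.

The object $P_k$ is a line bundle on the zero section of $\M(\lambda-k\alpha_i)=T^*\mathrm{Gr}$, where $\mathrm{Gr}$ is the Grassmannian of $k$-planes $V_i\subset W_i\{1\}$. The normal bundle is $\Omega^1\{2\}$. By Bott's theorem (see \cite{Sn}), $H^r(\mathrm{Gr},\Omega^p\otimes\det V_i)$ vanishes unless $p=r=N$, when it is $\bigwedge^kW_i\{k\}$. Therefore $R\Hom(P_k,Y_iP_k)\cong\bigwedge^kW_i\sh{-2N}\{k\}$. By adjunction,
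\[
 E_i^{(k)}Y_iP_k\cong\textstyle\bigwedge^kW_i\otimes P\sh{-N}\{k\}.
\]
Put $y=t_{\varpi_i}s_i$, so that $Y_i=T_yT_i$. By (K6), $T_iP_k\cong P_{m-k}\sh{-N}\{k\}$. The shifts cancel, and we get
\begin{equation}\label{eq:key}
 E_i^{(k)}\,T_y\,F_i^{(m-k)}P\cong\textstyle\bigwedge^kW_i\otimes P .
\end{equation}

Choose a reduced expression $y=s_{j_l}\cdots s_{j_1}\pi$, with $\pi$ of length $0$. The roots $\beta_r=\pi^{-1}s_{j_1}\cdots s_{j_{r-1}}\alpha_{j_r}$ are the positive roots made negative by $y$. They have the form $s_i\alpha+p\delta$, where $\alpha\ne\alpha_i$ is a positive root of $\g$. So the classical part of $\lambda-(m-k)\alpha_i+\beta_r$ is not $\le\lambda$. Consequently, in \eqref{eq:key} each $T_{j_r}$ is applied to an object killed by $E_{j_r}$, and acts there as a divided power $F_{j_r}^{(n_r)}$. Also $T_\pi F_i^{(m-k)}\cong F_{\pi i}^{(m-k)}T_\pi$.

Let $x\in W$ be the linear part of $\pi$, and put $u'=S_xu_\lambda$. As $\M(x\lambda)$ is a point, $\Psi(u')$ is the class of $T_\pi P$ up to a shift. Set
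\[
 u_k=e_i^{(k)}f_{j_l}^{(n_l)}\cdots f_{j_1}^{(n_1)}f_{\pi i}^{(m-k)}u',
\]
where the $n_r$ depend on $k$. Then \eqref{eq:key} gives $\Psi(u_k)=\binom mk\Psi(u_0)\ne0$.

We compute $u_k$ in the tensor product of (V1). The vector $u'$ is a tensor product of extremal vectors. The vector $f_{\pi i}^{(m-k)}u'$ is a sum over the subsets $J$ of $k$ of the factors $V(\varpi_i)$. In the term for $J$, the reflection $S_{\pi i}$ is applied to the other $m-k$ of these factors, and the coefficient is a power of $q$. By the weight argument above, $e_{j_r}$ kills every factor at the $r$th step. So $f_{j_r}^{(n_r)}$ applies $S_{j_r}$ to all factors, up to a power of $q$. After these steps, the weight of a factor in $J$ exceeds its weight for $k=0$ by $y\alpha_i=\delta-\alpha_i$. Finally $e_i^{(k)}$ acts on the factors in $J$. Hence
\[
 u_k=\sum_Jq^{c(J)}\prod_{\nu\in J}z_{i,\nu}\cdot u_0
\]
for some integers $c(J)$. The vector $u_0$ is $u_\lambda$ times a monomial, which is a character of $G_\lambda$ by (V2). Again by (V2), the sum is symmetric, so $c(J)$ is constant. It is $0$ because $u_k$ is bar invariant. Thus $u_k=\mathsf e_ku_0$, and $\phi(\mathsf e_k)=\binom mk$.
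\end{proof}

\subsection{Lifting the global base}

\begin{Proposition}\label{prop:S}
There are objects $S_b\in\D$ $(b\in\B_W(\lambda))$ with $[S_b]=\Psi(G(b))$. They have the following properties.

\textup{(1)} $\Ext^k(S_b,S_{b'}\{-m\})=0$ in $\D$ unless $k=m$, and
\[
 \sum_kq^k\dim\Hom^k(S_b,S_{b'})=(G(b),G(b'))_W\in\delta_{bb'}+q\Z[q].
\]

\textup{(2)} For $i\in\aI$, each of $E_i^{(r)}S_b$ and $F_i^{(r)}S_b$ is a direct sum of objects $S_{b'}\sh k$, with multiplicities invariant under $k\mapsto-k$.
\end{Proposition}

\begin{proof}
Write $G(b)=gS_wu_\lambda$ as in Lemma~\ref{lem:Dem}. The vector $S_w[P]$ is the class of an object, obtained by applying divided powers to $P$. By Theorem~\ref{thm:2} and \cite{VV11}, $g$ is the class of a direct summand of a shifted product of the $E_i$. Applying this summand gives $S_b$. Thus $[S_b]=x_b[P]$, where $x_b\in\Uq'(\ag)$ is bar invariant and $x_bu_\lambda=G(b)$.

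For $X,Y\in\D$ put
\[
 \langle X,Y\rangle=\sum_{k,m}q^kt^m\dim\Hom(X,Y\sh k\{m\}).
\]
This is a pairing on $K^\oplus$, linear in $Y$ and antilinear in $X$. By (K1), $\langle xX,Y\rangle=\langle X,\psi(\overline x)Y\rangle$. If $b$ and $b'$ have the same weight, then (V2) and (V3) give
\[
 \psi(x_b)G(b')=\sum_s(sG(b),G(b'))\,su_\lambda .
\]
Apply $\Psi$ and Proposition~\ref{prop:phi}. We obtain $\langle S_b,S_{b'}\rangle=(G(b),G(b'))_W$, which does not involve $t$. Together with \eqref{eq:form}, this is (1).

In particular the $S_b$ are indecomposable, and no two of their shifts are isomorphic. The vectors $e_i^{(r)}G(b)$ and $f_i^{(r)}G(b)$ are combinations of the $sG(b')$ with bar invariant coefficients in $\Z[q^{\pm1}]$. So (2) follows from Proposition~\ref{prop:phi} and the Krull-Schmidt theorem.
\end{proof}

\subsection{The $t$-structure}
Let $\overline\D$ be defined like $\D$, but without equivariance. In the braid group we have $\cL=T_{t_{2\rho}}^{-1}$, where $\rho=\sum\varpi_i$ and $t_{2\rho}\in\aW$. So tensoring with $\cL$ is a product of kernels $T_i^{-1}$ $(i\in\aI)$.

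\begin{Proposition}\label{prop:gen}
The $S_b$ are the simple objects of a bounded $t$-structure on $\overline\D$, whose heart has finite length. The same holds for the $S_b\{m\}$ in $\D$.
\end{Proposition}

\begin{proof}
Let $\D'\subset\overline\D$ be the thick subcategory generated by the $S_b$. By Proposition~\ref{prop:S}(2) it is stable under all $E_i^{(r)}$ and $F_i^{(r)}$. Hence it is stable under $T_i^{\pm1}$, and under $\cL^{\pm1}$. The powers of $\cL$ generate the perfect complexes, so $\D'$ is a tensor ideal. By \cite{Th} it consists of all complexes supported on certain closed subsets $Z(\mu)\subset\La(\mu)$.

We show $Z(\mu)=\La(\mu)$ by descending induction on $\mu$. This is clear for $\mu=\lambda$. For $\mu\ne\lambda$, a point $x\in\La(\mu)$ is a nonzero nilpotent representation. It has a subrepresentation $x'\in\La(\mu+\alpha_i)$ for some $i\in I$. By induction $\cO_{x'}\in\D'$, and $x$ lies in the support of $F_i\cO_{x'}$.

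Thus the $S_b$ generate $\overline\D$. By Proposition~\ref{prop:S}(1) they form a simple-minded collection, and the first assertion follows (see \cite{KY}). An equivariant object maps nontrivially to a simple quotient of its top cohomology, and the map can be chosen homogeneous. Induction on the total length shows that the $S_b\{m\}$ generate $\D$, which gives the second assertion.
\end{proof}

The next proof adapts the perversity of Rickard complexes, due to Chuang-Rouquier.

\begin{Proposition}\label{prop:pos}
Each $T_i$ $(i\in\aI)$ is left $t$-exact. Hence tensoring with $\cL$ is right $t$-exact.
\end{Proposition}

\begin{proof}
We work in $\overline\D$, and call $(\mu,\alpha_i)$ the $i$-weight. For $m\ge0$, apply all products of $E_i$ and $F_i$ to the simple objects of $i$-weight at least $m$. Let $\D_m$ be the triangulated subcategory generated by the simple objects which occur. It is stable under $E_i$, $F_i$ and $T_i^{\pm1}$, and it contains all objects of $i$-weight $\pm m$. The $t$-structure induces one on $\D_m$ and on $\D_m/\D_{m+1}$.

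Let $Y$ be a simple object of this quotient of $i$-weight $m$. Then $E_iY=0$, and adjunction gives $\End(F_i^{(k)}Y)=\End(Y)=\C$ for $0\le k\le m$. By Proposition~\ref{prop:S}(2), $F_i^{(k)}Y$ is therefore simple. Every simple object of the quotient arises in this way. So (K6) shows that, in $i$-weight $n$, the functor $T_i[p(m)]$ is $t$-exact on the quotient, where $p(m)=(m^2-n^2)/4$.

Fix $n$, and let $m\ge|n|$ have the same parity as $n$. We prove by descending induction on $m$ that $T_i[p(m)]$ is left $t$-exact on $\D_m$. Let $S\in\D_m$ be simple, and suppose that the lowest cohomology of $T_iS$ is in degree $j<p(m)$. This cohomology lies in $\D_{m+2}$. So there is a nonzero map $T_i^{-1}S'[-j]\to S$ with $S'\in\D_{m+2}$ simple. By induction and adjunction, the source lies in degrees $\le j-p(m+2)<0$. This is a contradiction. The case $m=|n|$ is the assertion.
\end{proof}

\section{A tilting bundle}

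Fix $\mu$, and put $X=\M(\mu)$. In this section all objects and morphisms are equivariant, $\Ext^*$ is the sum over all cohomological degrees, and $S=\bigoplus S_b$ is the sum over the $b$ of weight $\mu$.

Choose an equivariant closed embedding $X\subset\mathbb P^l\times\operatorname{Spec}R$, where $R$ is a positively graded polynomial ring mapping onto $\C[\M_0]$. Put $G=\bigoplus_{j=0}^l\cO(-j)$, and let $K$ be the Koszul complex on the generators of $R$. For a quasi-coherent complex $\cF$, consider the complex of graded $R$-modules
\[
 H(\cF)=\bigoplus_mR\Hom(G,\cF\{m\}).
\]
We refer to $m$ as the \emph{degree}. By Beilinson's resolution, $\cF$ is bounded coherent if and only if $H(\cF)$ is perfect over $R$. The object $G\otimes K^\vee$ lies in $\D$, so it is built from finitely many shifts of the $S_b$. The canonical bundle of $X$ is a shift of $\cO$, so Serre duality applies to pairs of objects one of which lies in $\D$.

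The following construction of projective objects from simple ones goes back to Rickard; see \cite{KY}.

\begin{Proposition}\label{prop:proj}
There are bounded coherent complexes $\cE_b$ such that $\Ext^*(\cE_b,S_{b'}\{-m\})$ is $\C$, in cohomological degree $0$, if $b=b'$ and $m=0$, and vanishes otherwise. They generate the derived category of $X$.
\end{Proposition}

\begin{proof}
For a bounded coherent complex $\cF$, let $r_N\cF$ be the fiber of the canonical map
\[
 \cF\to\bigoplus_{b'}S_{b'}\{-N\}\otimes\Ext^*(\cF,S_{b'}\{-N\})^* .
\]
By Proposition~\ref{prop:S}(1), the operation $r_N$ kills $\Ext^*(-,S\{-N\})$. It does not change $\Ext^*(-,S\{-m\})$ for $m<N$.

Put $X_0=S_b$ and $X_N=r_NX_{N-1}$. Then $X_N$ has the required property for $m\le N$. The map $H(X_N)\to H(X_{N-1})$ is a quasi-isomorphism in degrees less than $N-c$, for a constant $c$. Let $\cE_b$ be the homotopy limit of the $X_N$. The degrees in $H(\cE_b)$ are bounded below. For every perfect complex $\cF$ we have
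\begin{equation}\label{eq:approx}
 \Ext^*(\cF,\cE_b)=\Ext^*(\cF,X_N)\qquad\text{for }N\gg0 .
\end{equation}
By Serre duality, $\Ext^*(S_{b'}\{m\},\cE_b)$ is therefore one dimensional for one pair $(b',m)$, and zero for the others. It follows that $H(\cE_b)\otimes_RK$ has finite dimensional cohomology. By the graded Nakayama lemma, $H(\cE_b)$ is perfect. So $\cE_b$ is bounded coherent, and Serre duality gives the stated values of $\Ext^*$.

Say that a bounded coherent complex $\cF$ has \emph{order $\ge N$} if $\Ext^*(\cF,S\{-m\})=0$ for $m<N$. In this case Serre duality shows that $H(\cF)\otimes_RK$ lives in degrees $\ge N-c'$, for a constant $c'$. By Nakayama's lemma, so does $H(\cF)$. In particular a nonzero $\cF$ has a finite order $N$.

The groups $\Ext^*(\cE_b\{-N\},r_N\cF)$ do not change when we apply $r_{N+1},r_{N+2},\dots$ to $r_N\cF$. These operations make the order arbitrarily large, so the groups vanish. Hence the maps $\cE_b\{-N\}\to S_b\{-N\}$ give a morphism
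\[
 \bigoplus_b\cE_b\{-N\}\otimes\Ext^*(\cF,S_b\{-N\})^*\to\cF
\]
which induces an isomorphism on $\Ext^*(-,S\{-N\})$. Its cone has a smaller value of the finite number $\sum_m\dim\Ext^*(-,S\{m\})$. By induction, $\cF$ is built from shifts of the $\cE_b$. This applies to $G$, which generates the derived category with or without equivariance.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
(1) We claim that $X_N$ is an iterated extension of $S_b$ and of objects $S_{b'}\{-m\}[j]$ with $1\le m\le N$ and $j\ge0$. Assume this for $X_{N-1}$. By Proposition~\ref{prop:S}(1), $\Ext^k(X_{N-1},S\{-N\})=0$ for $k\le0$, and the claim follows for $X_N$.

So $X_N$ lies in $\D^{\le0}$. By Proposition~\ref{prop:pos}, so does $X_N\otimes\cL^n$ for $n\ge0$. We have $\Ext^{>0}(\cE,\cF)=0$ for all $\cF\in\D^{\le0}$, by Proposition~\ref{prop:proj}. Using \eqref{eq:approx} for all shifts $\{m\}$, we get
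\[
 H^{>0}(X,\cE^\vee\otimes\cE\otimes\cL^n)=0\qquad\text{for all }n\ge0 .
\]
We conclude by an argument with braid positivity, in the spirit of \cite{BM,CKo}. Since $\cL$ is ample, $\cE^\vee\otimes\cE$ has no cohomology sheaves in positive degrees. So the derived fiber of $\cE$ at any point is concentrated in one cohomological degree. As $X$ is connected, $\cE$ is a shifted vector bundle. It is tilting by the case $n=0$ and Proposition~\ref{prop:proj}.

(2) By \eqref{eq:approx} and the claim above, $\Hom(\cE_{b'},\cE_b\{m\})$ vanishes for $m<0$, and is $\C^{\delta_{bb'}}$ for $m=0$. So $A$ is nonnegatively graded, and $A_0$ is a product of copies of $\C$. By Proposition~\ref{prop:proj}, the $S_b$ correspond to the simple $A_0$-modules. Proposition~\ref{prop:S}(1) now says that $A$ is Koszul.

(3) By Proposition~\ref{prop:phi}, $\Psi$ factors through $W(\lambda)$. Compose it with the natural map from $K^\oplus$ to the Grothendieck group of $\D$, which is $\bigoplus_\mu K^{\C^*}(\La(\mu))$. On this group $q$ acts as $-\{1\}$, and $e_i$, $f_i$ act by the kernels $E_i$, $F_i$. By Proposition~\ref{prop:gen}, the classes $[S_b]$ form a base of it over $\Z[q^{\pm1}]$.

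(4) The first formula is Proposition~\ref{prop:S}(1). The $k$th term of the minimal projective resolution of $S_b$ is $\bigoplus_{b'}\cE_{b'}\{-k\}\otimes\Hom^k(S_b,S_{b'})^*$. Applying $\Hom(\cE_{b''},-)$ and taking Hilbert series gives the second assertion.
\end{proof}

\begin{Remark}
The action in Theorem~\ref{thm:1}(3) is the geometric one in the normalization of \cite{CKL3}, with the affine generators obtained from the braid group as in Beck's isomorphism \cite{Be}. The bases of \cite{Lu00,VV03} live in $K$-groups which are also equivariant for a maximal torus of $G_\lambda$. We have worked with $\C^*$ alone, so Theorem~\ref{thm:1} concerns the specialization of the global base at the identity of that torus. In \cite{BM} the tilting bundle is further identified with one coming from quantization in positive characteristic. We expect the same for $\cE$, which would relate the $S_b$ to modular representations of quantized quiver varieties. That identification is not proved here.
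\end{Remark}

\begin{thebibliography}{CKL3}
\bibitem[Be]{Be} J. Beck, \emph{Braid group action and quantum affine algebras}, Comm. Math. Phys. 165 (1994).
\bibitem[BN]{BN} J. Beck and H. Nakajima, \emph{Crystal bases and two-sided cells of quantum affine algebras}, Duke Math. J. 123 (2004).
\bibitem[BM]{BM} R. Bezrukavnikov and I. Mirkovi\'c, \emph{Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution}, Ann. of Math. 178 (2013).
\bibitem[Br]{Br} J. Brundan, \emph{On the definition of Kac-Moody 2-category}, Math. Ann. 364 (2016).
\bibitem[Ca]{Ca} S. Cautis, \emph{Rigidity in higher representation theory}, arXiv:1409.0827.
\bibitem[CK1]{CK12} S. Cautis and J. Kamnitzer, \emph{Braiding via geometric Lie algebra actions}, Compos. Math. 148 (2012).
\bibitem[CK2]{CK18} S. Cautis and J. Kamnitzer, \emph{Quantum K-theoretic geometric Satake: the $SL_n$ case}, Compos. Math. 154 (2018).
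\bibitem[CKL1]{CKL1} S. Cautis, J. Kamnitzer and A. Licata, \emph{Coherent sheaves and categorical $\mathfrak{sl}_2$ actions}, Duke Math. J. 154 (2010).
\bibitem[CKL2]{CKL2} S. Cautis, J. Kamnitzer and A. Licata, \emph{Derived equivalences for cotangent bundles of Grassmannians via categorical $\mathfrak{sl}_2$ actions}, J. Reine Angew. Math. 675 (2013).
\bibitem[CKL3]{CKL3} S. Cautis, J. Kamnitzer and A. Licata, \emph{Coherent sheaves on quiver varieties and categorification}, Math. Ann. 357 (2013).
\bibitem[CKo]{CKo} S. Cautis and C. Koppensteiner, \emph{Exotic t-structures and actions of quantum affine algebras}, J. Eur. Math. Soc. 22 (2020).
\bibitem[CL]{CL} S. Cautis and A. Lauda, \emph{Implicit structure in 2-representations of quantum groups}, Selecta Math. 21 (2015).
\bibitem[CR]{CR} J. Chuang and R. Rouquier, \emph{Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification}, Ann. of Math. 167 (2008).
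\bibitem[CB]{CB} W. Crawley-Boevey, \emph{Geometry of the moment map for representations of quivers}, Compos. Math. 126 (2001).
\bibitem[DK]{DK} I. Dumanski and V. Krylov, \emph{Noncommutative resolutions of affine Schubert varieties in type A and canonical bases}, arXiv:2606.15981.
\bibitem[FH1]{FH1} J. Fang and X. He, \emph{Canonical bases of tensor products and positivity properties}, arXiv:2510.12154.
\bibitem[FH2]{FH2} J. Fang and X. He, \emph{Multiplication from comultiplication in modified quantum groups}, arXiv:2611.41487.
\bibitem[Hi]{Hi} T. Hikita, \emph{Elliptic canonical bases for toric hyper-K\"ahler manifolds}, arXiv:2003.03573.
\bibitem[Ja]{Ja} J. C. Jantzen, \emph{Lectures on quantum groups}, Amer. Math. Soc., 1996.
\bibitem[Kal]{Kal} D. Kaledin, \emph{Derived equivalences by quantization}, Geom. Funct. Anal. 17 (2008).
\bibitem[KV]{KV} M. Kapranov and E. Vasserot, \emph{Kleinian singularities, derived categories and Hall algebras}, Math. Ann. 316 (2000).
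\bibitem[Kas]{Kas} M. Kashiwara, \emph{Crystal bases of modified quantized enveloping algebra}, Duke Math. J. 73 (1994).
\bibitem[KY]{KY} S. Koenig and D. Yang, \emph{Silting objects, simple-minded collections, t-structures and co-t-structures for finite-dimensional algebras}, Doc. Math. 19 (2014).
\bibitem[Lee]{Lee} S.-H. Lee, \emph{The crystal of the categorified quantum group}, arXiv:2609.30073.
\bibitem[Lu1]{LuB} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.
\bibitem[Lu2]{Lu00} G. Lusztig, \emph{Remarks on quiver varieties}, Duke Math. J. 105 (2000).
\bibitem[Mac]{Mac} I. G. Macdonald, \emph{Affine Hecke algebras and orthogonal polynomials}, Cambridge Univ. Press, 2003.
\bibitem[Na1]{Na98} H. Nakajima, \emph{Quiver varieties and Kac-Moody algebras}, Duke Math. J. 91 (1998).
\bibitem[Na2]{Na01} H. Nakajima, \emph{Quiver varieties and finite dimensional representations of quantum affine algebras}, J. Amer. Math. Soc. 14 (2001).
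\bibitem[Na3]{Na02} H. Nakajima, \emph{Extremal weight modules of quantum affine algebras}, Adv. Stud. Pure Math. 40 (2004).
\bibitem[Ne]{Ne} A. N\'emethi, \emph{Lattice cohomology of normal surface singularities}, Publ. Res. Inst. Math. Sci. 44 (2008).
\bibitem[Sn]{Sn} D. Snow, \emph{Cohomology of twisted holomorphic forms on Grassmann manifolds and quadric hypersurfaces}, Math. Ann. 276 (1986).
\bibitem[Th]{Th} R. Thomason, \emph{The classification of triangulated subcategories}, Compos. Math. 105 (1997).
\bibitem[VV1]{VV03} M. Varagnolo and E. Vasserot, \emph{Canonical bases and quiver varieties}, Represent. Theory 7 (2003).
\bibitem[VV2]{VV11} M. Varagnolo and E. Vasserot, \emph{Canonical bases and KLR-algebras}, J. Reine Angew. Math. 659 (2011).
\end{thebibliography}
\end{document}
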